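# Stability of vacuum for the Landau equation with Coulomb potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spatially inhomogeneous Landau–Coulomb equation on $\mathbb R^3\times\mathbb R^3$. We prove that every small, localized, non-negative datum in a Gevrey class launches a global smooth solution, which disperses and converges along free trajectories to a family of Maxwellians. No lower bound or non-degeneracy is assumed, and the datum may be compactly supported. The main ingredient is a large data theorem for the homogeneous equation: the linearized flow around a solution of size $N$ is bounded by $\exp(\log^CN)$.

## 1. Introduction

We study the Landau equation with Coulomb potential,
$$\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=1}=F_0\ge0,\qquad x,v\in\mathbb R^3,\tag{1.1}$$
where
$$Q(g,h)=\nabla_v\cdot\int a(v-v_*)\big[g(v_*)\nabla h(v)-h(v)\nabla g(v_*)\big]dv_*,\qquad a(z)=\frac{\Pi(z)}{|z|},$$
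and $\Pi(z)$ is the orthogonal projection onto $z^\perp$. Starting at $t=1$ is only a convenience.

We ask whether the vacuum $F\equiv0$ is stable. For the kernels $|z|^{\gamma+2}\Pi(z)$ with $\gamma>-2$, this was proven by Luk [Lu] and Chaturvedi [C]. In that range collisions are a time-integrable perturbation of free transport. Chaturvedi and Luk [CL] showed that in the physical case $\gamma=-3$ collisions act for all time, even near small traveling Maxwellians. They noted that a proof of stability of vacuum would therefore have to be of a different kind.

The difficulty is visible in the variables
$$F(t,x,v)=G(t,y,w),\qquad y=x/t,\qquad w=tv-x,$$
in which (1.1) becomes
$$\mathcal TG:=\partial_tG+t^{-2}w\cdot\nabla_yG=Q(G,G).\tag{1.2}$$
Transport fades, but collisions do not. Following Li [Li], we call $G(t,y,\cdot)$ a *leaf*. A leaf of mass $m$, however small, undergoes a fully nonlinear homogeneous Landau evolution at times $t\sim1/m$.

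Li constructed global solutions for data $\varepsilon\rho_0(v)F_1(x,v)$, where $\rho_0$ is positive and analytic and $F_1(\cdot,v)$ is a perturbed Gaussian. For such data the normalized leaves form a controlled family. For general small data they do not. Wherever $m$ tends to zero, the normalized leaves can be arbitrarily large and can have structure on many scales. We treat this general case.

For $s>1$, set
$$\|F_0\|_{\mathcal G^s}=\sup_{k\ge0}\ \sup_{x,v}\ (k!)^{-s}e^{(|x|+|v|)^{1/s}}|\nabla^k_{x,v}F_0|.$$

**Theorem 1.1.** *For every $s>1$ there is $\varepsilon_0>0$ such that the following holds whenever $F_0\ge0$ and $\|F_0\|_{\mathcal G^s}\le\varepsilon_0$.*

1. *(Global existence) Equation (1.1) has a global smooth solution $F\ge0$. It is unique among non-negative solutions for which all $\langle x-tv\rangle^n\nabla^jF$ are bounded on bounded time intervals.*
2. *(Stability and dispersion) We have $F\le\epsilon\langle x-tv\rangle^{-6}$, and hence $\int F\,dv\le C\epsilon t^{-3}$, where $\epsilon\to0$ as $\|F_0\|_{\mathcal G^s}\to0$.*
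3. *(Thermalization) There is a continuous function $M_\infty(y,w)$, with the same total mass as $F_0$, such that each $M_\infty(y,\cdot)$ is a Maxwellian or zero, and*
$$|F(t,x,v)-M_\infty(x/t,\,tv-x)|\le Ct^{-1/2}\langle x-tv\rangle^{-6}.$$
*In particular $F(t,x+tv,v)\to M_\infty(v,-x)$ as $t\to\infty$.*

The proof rests on a result for the homogeneous equation $\partial_tf=Q(f,f)$. Write
$$[g]_n=\sum_{j\le n}\sup_v\langle v\rangle^n|\nabla^jg|,\qquad\mathcal L_fu=Q(f,u)+Q(u,f).$$

**Theorem 1.2.** *There are absolute constants $n_0$ and $C$ with the following property. Let $N\ge C$, and let $f$ be the homogeneous solution with Schwartz datum $f_0\ge0$, where $\int f_0=1$ and $[f_0]_{n_0}\le N$. If $u$ is a rapidly decaying classical solution of $\partial_tu=\mathcal L_fu+S$, then for $0\le t\le N$,*
$$\|u(t)\|_{(C^4)^*}\le\exp(\log^CN)\Big(\|u(0)\|_{L^1}+\int_0^t\|S\|_{L^1}\Big).$$

Theorem 1.2 is proven in Section 6, and Theorem 1.1 in Section 9.

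**Remark 1.3** (The class of data). Since $s$ is arbitrary, Theorem 1.1 covers small multiples of every non-negative compactly supported Gevrey function. It also covers all small non-negative Gevrey data near a traveling Maxwellian of small amplitude, with no relation between the perturbation and the amplitude.

**Remark 1.4** (Finite regularity). We do not treat data of finite regularity. For such data a normalized leaf has size $m^{-\delta}$ rather than $\log^C(1/m)$, and our method would need a polynomial bound in Theorem 1.2.

### 1.1. Ideas of the proof

**1.1.1. The need for Theorem 1.2.** When a leaf of mass $m$ starts to evolve, the leaves that interact with it agree with it up to a relative error $m^c$. Its normalized size is $N=\log^C(1/m)$. Grönwall's inequality allows the error to grow by a factor $\exp(N^C)$, which would leave us with the large data inhomogeneous problem. Theorem 1.2 reduces the factor to $m^{-o(1)}$.

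**1.1.2. Cores.** Up to logarithms, the linearized flow grows at the rate $\|f\|_{L^\infty}$, so a bound $f\le(\log N)^C/t$ would suffice. This bound is false, since Maxwellians are stationary. We show that they are the only obstruction: the bound holds outside a disjoint family of balls, each containing one cold, isolated, nearly Maxwellian *core*. The proof localizes the entropy and the Fisher information.

**1.1.3. The linear estimate.** We estimate $\int f|\nabla\phi|^2$ for solutions $\phi$ of the dual equation. Near a core we subtract a collision invariant from $\phi$ and use the coercivity of the linearized operator. Particles falling into the core are stretched radially by its drag, and we compensate for this with an anisotropic weight of order $|v|^{-9/2}$. The exponent must exceed $4$ to beat the stretching. It must stay below $5$ for the errors to be controlled by the energy of the core.

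**1.1.4. Three regimes.** We follow each leaf on a ball in $y$ that shrinks faster than transport can cross it. While the leaf is light, we propagate Gevrey regularity with a radius $\log^{-C}t$. During its relaxation we use Theorem 1.2. Afterwards we use energy estimates around a sequence of constant Maxwellians.

### 1.2. Related works

**1.2.1. Vacuum and traveling Maxwellians.** Stability of vacuum for the cutoff Boltzmann equation goes back to Illner–Shinbrot [IS]. For scattering near traveling Maxwellians, see [BGGL]. The works closest to ours are [Lu, C, CL, Li]. The picture of leaves that first follow the homogeneous flow and then stay near Maxwellians is developed in [Li]. That paper also treats $-3<\gamma\le-2$ and obtains finer asymptotics for its class of data. The instantaneous filling of vacuum was proven in [HST]. We need a different, polynomial version (Lemma 7.4).

**1.2.2. The homogeneous equation.** Global regularity is due to Guillen–Silvestre [GS], and Lemma 4.2 is a localization of their argument. For the production of Fisher information see [DGGL], and for local entropy inequalities see [GIJV]. Stability estimates of Grönwall type appear in [F, T]. Our functional $\int f|\nabla\phi|^2$ is dual to the linearization of the Wasserstein distance used in [F]. The moment estimate in Lemma 3.1 follows [CDH], and inequality (3.2) is from [DV].

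### 1.3. Outline of the paper

**Section 2** fixes notation. For the homogeneous equation, **Section 3** gives global estimates, **Section 4** gives local estimates, **Section 5** describes the cores, and **Section 6** proves Theorem 1.2. For the inhomogeneous equation, **Section 7** sets up a bootstrap argument, **Section 8** follows a single leaf, and **Section 9** concludes.

## 2. Notations

**The collision operator.** We write $z=v-v_*$, $g_*=g(v_*)$ and $|\eta|_A^2=A\eta\cdot\eta$. Let $b=\nabla\cdot a=-2z/|z|^3$, $\bar a[g]=a*g$ and $\bar b[g]=b*g$. Then
$$Q(g,h)=\bar a[g]:\nabla^2h+8\pi gh=\nabla\cdot(\bar a[g]\nabla h-\bar b[g]h).$$
Set
$$\mathcal G_{v_*}\phi(v)=a(z):\nabla^2\phi(v)+2b(z)\cdot\nabla\phi(v),\qquad\mathcal K\phi=\mathcal G_{v_*}\phi(v)+\mathcal G_v\phi(v_*).$$
Then $\mathcal L_g^*\phi=\int g_*\mathcal K\phi\,dv_*$. With $\xi=\nabla\log g$,
$$\int\phi\,Q(g,g)=\tfrac12\iint gg_*\mathcal K\phi=-\tfrac12\iint gg_*\,a(z)(\xi-\xi_*)\cdot(\nabla\phi-\nabla\phi_*).\tag{2.1}$$
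This remains true if $a$ and $\mathcal K$ are multiplied by a function of $|z|$. We have $|\mathcal K\phi|\le C|z|^{-1}\sup_{[v,v_*]}|\nabla^2\phi|$. Moreover $\mathcal K$ annihilates the *invariants*, that is, the span of $1,v,|v|^2$. The entropy dissipation is $D(g)=\frac12\iint gg_*|\xi-\xi_*|_a^2$.

**Scaling.** If $f$ solves the homogeneous equation, so does $\lambda f(t_0+\lambda t,\,v_0+Rv)$ for all $\lambda,R>0$.

**Known results.** We use the following.

- **(R1)** [GS, Theorems 1.1 and 1.2, Remark 1.3] Smooth, sufficiently decaying data launch global smooth homogeneous solutions, and $\int|\nabla f|^2/f$ does not increase.
- **(R2)** [GS]; see also [J]. If $W$ is an even function on $S^2$ and $\Gamma_2(W)=|\nabla_\sigma^2W|^2+|\nabla_\sigma W|^2$, then $\int e^W\Gamma_2(W)\ge\frac{19}4\int e^W|\nabla_\sigma W|^2$.
- **(R3)** [G] Let $M$ be the standard Maxwellian. Then $\mathcal L_M(MP)=0$ for invariants $P$. If $\varphi$ is orthogonal to the invariants in $L^2(M)$, then
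$$-\int\varphi\,\mathcal L_M(M\varphi)\ge c\int M\langle v\rangle^{-3}(|\nabla\varphi|^2+\varphi^2).$$
- **(R4)** We use the classical local boundedness, $L^p$ and Schauder estimates for parabolic equations, in the form that needs no time regularity of the coefficients. We also use the following kinetic estimate [BCM, PR]. If $(\partial_t+v\cdot\nabla_x-A:\nabla_v^2)h=S$ in a unit cylinder, with $A$ Lipschitz and close to the identity, then for some $\gamma_0>0$ the norms $\|h\|_{C^{\gamma_0}}$ and $\|\nabla_vh\|_\infty$ on the half cylinder are at most $C(\|h\|_\infty+\|S\|_\infty)$.

If the coefficients and their ellipticity are controlled by $\Gamma$, the constants in (R4) are at most $\Gamma^C$. For local boundedness this comes from Moser's iteration. For the others, rescale to cylinders of size $\Gamma^{-C}$ and change variables linearly.

Finally, we use Glaeser's inequality: if $g\ge0$ on $B_d(x)$, then
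$$|\nabla g(x)|^2/g(x)\le C\sup_{B_d(x)}\big(|\nabla^2g|+|\nabla g|/d\big).\tag{2.2}$$

## 3. Global estimates for the homogeneous equation

**Lemma 3.1.** *For every $n$ there are $n'$ and $C$ such that, if $\int f_0=1$, $[f_0]_{n'}\le N$ and $N\ge2$, then $[f(t)]_n\le N^C(1+t)^{1/n}$ for all $t\ge0$.*

*Proof.* By (2.2) and (R1), the Fisher information stays below $N^C$. The Sobolev and Hardy inequalities give $\|f\|_{L^3}+|\bar a|+|\nabla\bar a|\le N^C$. Since energy is conserved, for every line a fixed part of the mass lies in $B_{N^C}$ at distance at least $N^{-C}$ from it. Hence $\bar a\ge N^{-C}\langle v\rangle^{-3}$. Also $\int_0^\infty D\,dt\le N^C$.

Let $\phi=\langle v\rangle^k$ with $k\ge3$, and $M_k=\int\phi f$. Split (2.1) with a cutoff $\chi(|z|)$ at $|z|\sim1$. By Cauchy–Schwarz, the near part is at most $C\sqrt D\,M_{k-2}$. For $|v_*|\le|v|$, considering separately the case $\langle v_*\rangle\le c|v|$ gives
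$$(1-\chi)\mathcal K\phi\le-c\langle v\rangle^{k-3}+C\langle v\rangle^{k-4}\langle v_*\rangle^2.$$
Since $M_{k-2}^2\le M_{k-3}M_{k-1}$, we get $M_k'\le N^C+CDM_{k-1}$. By induction, $M_k\le N^{C_k}(1+t)$.

By (R4), $|\nabla^jf|\le(N\langle v\rangle)^{C_j}$ uniformly in time. Interpolate this with $\int_{B_1(v)}f\le C(M_k\langle v\rangle^{-k})^{1/n}$ for large $k$. ∎

For a radial function $h$ and $r=|v|$,
$$\bar a[g]:\nabla^2h=\Big(h''-\frac{h'}r\Big)\bar a_{rr}+\frac{h'}r\operatorname{tr}\bar a,\qquad\bar a_{rr}\le\int g_*\frac{\min(|v_*|,|z|)^2}{|z|^3}\,dv_*.\tag{3.1}$$

**Lemma 3.2.** *Let $0<\alpha\le1$ and $0\le g\le\Gamma\rho\langle v\rangle^{-6}$, where $\rho=\int g$ and $\Gamma\ge1$. For $|v|\ge C_\alpha\Gamma$,*
$$Q(g,e^{-\langle v\rangle^\alpha})\le-c_\alpha\rho\langle v\rangle^{-3}e^{-\langle v\rangle^\alpha}.$$

*Proof.* In this region $\operatorname{tr}\bar a\ge c\rho/r$ and $\bar a_{rr}\le C\Gamma\rho r^{-3}$. Insert these bounds in (3.1). ∎

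Let $g$ have mass $m$, covariance matrix $\Sigma$ and Fisher matrix $\mathcal I=\int g\,\xi\otimes\xi$. Expanding the square and integrating the cross term by parts gives
$$D_0(g):=\tfrac12\iint gg_*|z\times(\xi-\xi_*)|^2\ \ge\ m\,(\operatorname{tr}\Sigma-\Sigma):\mathcal I-6m^2.\tag{3.2}$$
Normalize $m=1$ and $\operatorname{tr}\Sigma=3$, and let $M$ be the Maxwellian with the moments of $g$. The right side of (3.2) then equals
$$\int g\,|\nabla\log(g/M)|^2_{3-\Sigma}+|\Sigma-\mathrm{Id}|^2.\tag{3.3}$$

**Lemma 3.3.** *Let $2\le K\le\Gamma$ and $0<\epsilon\le\frac12$. Suppose that on $[0,T]$ the solution $f$ satisfies*
$$\|f\|_{C^2(B_{4K})}\le\Gamma,\qquad\int_{B_K}f\ge\Gamma^{-1},\qquad\sup_{B_{4K}\setminus B_K}f+\int_{|v|\ge K}\frac f{|v|}\le\epsilon.$$
*Then there are Maxwellians $M(t)$ with*
$$\|f1_{B_{4K}}-M\|_{L^1\cap L^\infty}\le\Gamma^C\big(\epsilon^c+e^{-t/\Gamma^C}\big).$$
*Their mass, momentum and energy are within $\Gamma^C\epsilon$ of those of $f1_{B_K}$, and have time derivatives at most $\Gamma^C\epsilon^{1/2}$.*

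*Proof.* Let $g=\zeta(f+\epsilon)$, where $\zeta=1$ on $B_{2K}$, $\zeta>0$ in $B_{3K}$, and $\zeta$ vanishes to fourth order on $\partial B_{3K}$. Let $M$ have the moments of $g$. Since $|\nabla f|\le C\Gamma\epsilon^{1/2}$ where $\nabla\zeta\ne0$,
$$|\partial_tg-Q(g,g)|\le\Gamma^C\epsilon^{1/2}1_{B_{3K}}.$$
Hence $H=\int g\log(g/M)$ satisfies $H'\le-D(g)+\Gamma^C\epsilon^{1/3}$.

The eigenvalues of the covariance of $g$ lie in $[\Gamma^{-C},\Gamma^C]$, and $D(g)\ge(6K)^{-3}D_0(g)$. So (3.2), (3.3) and the logarithmic Sobolev inequality give $D(g)\ge\Gamma^{-C}H$. Conclude by Pinsker's inequality and interpolation. ∎

## 4. Local entropy and Fisher information

In Sections 4–6, $f$ is the solution in Theorem 1.2 on $[0,2N]$, or a rescaling of it with parameters bounded by powers of $N$. By Lemma 3.1, $[f]_n\le N^C$ for as large a fixed $n$ as we need.

We may assume that $\nabla\log f$ and its derivatives are bounded. Indeed, add $\varepsilon\langle v\rangle^{-n_0}$ to $f_0$, use the maximum principle as in Proposition 7.2, and let $\varepsilon\to0$ at the end. This serves only to justify integrations by parts.

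**Conventions.** Put $L=\log N$. We write $A\lesssim B$ if $A\le L^CB$. The exponents in a conclusion may depend on those in the hypotheses. A *cutoff* is a smooth function $0\le\zeta\le1$, supported in $B_{10}$, whose derivatives are $\lesssim1$. We set
$$\xi=\nabla\log f,\qquad\nu(t)=\int\langle v\rangle^{-1}f.$$
Given $r_0\le1/10$ with $r_0\gtrsim1$, we split
$$a=a^<+a^>=\chi_1^2a+\chi_2^2a,$$
where $\chi_1,\chi_2$ are fixed smooth functions of $|z|/r_0$, with $\chi_2=0$ for $|z|\le r_0/2$ and $\chi_1=0$ for $|z|\ge r_0$. The corresponding parts of $Q$ are called *near* and *far*.

### 4.1. Entropy

Given a cutoff $\zeta$, let $\Omega$ be the $r_0$-neighborhood of its support. On a time interval $J$ with $|J|\le1$, define
$$m(t)=\int_\Omega f,\qquad\bar m=\sup_Jm+e^{-L^2},\qquad U(t)=\inf_{v\in\Omega}\int_{|z|\ge2r_0}\frac{f_*}{|z|}\,dv_*,$$
$$H=\int\zeta^4f(\log f-1),\qquad\mathcal A=\int\zeta^4f|\xi|^2_{\bar a^>},$$
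$$\mathcal D=\iint ff_*|\zeta^2\xi-\zeta_*^2\xi_*|^2_{a^<},\qquad\mathcal N=\iint_{|z|\le r_0}\frac{\zeta^2ff_*}{|z|}.$$

**Lemma 4.1.** *Assume $\nu\lesssim1$ on $J$.*

*(a) We have*
$$H'+\mathcal A+\tfrac14\mathcal D\ \lesssim\ \bar m+\iint_{|z|\le r_0}\frac{ff_*}{|z|}\sup_{[v,v_*]}|\nabla\zeta^2|^2\ \lesssim\ \bar m+\mathcal N.$$

*(b) For $V\ge0$, with the supremum taken over all spheres $S$,*
$$\int\zeta^2fV\lesssim\sup_S\|V\|_{L^2(S\cap B_{10})}\big((m\mathcal A/U)^{1/2}+m\big).$$

*(c) If $U\gtrsim m^2$ on $J$, then $H'\lesssim\bar m$, $\int_J\mathcal A\lesssim\bar m$ and $\|\mathcal N\|_{L^2(J)}\lesssim\bar m$. If $U\gtrsim1$, then $\|\mathcal N\|_{L^2(J)}\lesssim\bar m^2$.*

*Proof.* Note that $f(1+\log^2f)\lesssim f+e^{-L^3}$. In particular $|H|\lesssim\bar m$.

(a) The far part is a linear diffusion whose coefficients are $\lesssim1$ in $C^2(\Omega)$. Its contribution to $H'$ is $-\mathcal A$, up to an error $\lesssim\bar m$. With $\varphi=\zeta^2$ and $\Xi=\varphi\xi-\varphi_*\xi_*$, formula (2.1) shows that the near part contributes
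$$-\tfrac12\mathcal D+\tfrac12\iint(\varphi-\varphi_*)^2a^<\nabla f\cdot\nabla f_*-2\iint ff_*\log f\ a^<\nabla\varphi\cdot\big(\Xi+(\varphi_*-\varphi)\xi_*\big).$$
Apply Young's inequality to the term containing $\Xi$. In the other terms, integrate $\nabla f$ and $\nabla f_*=f_*\xi_*$ by parts. Since $|\nabla^ja^<|\le C|z|^{-1-j}$, all resulting kernels are at most $C|z|^{-1}\sup_{[v,v_*]}|\nabla\varphi|^2$. Finally, $|\nabla\varphi|\lesssim\zeta(v)+|z|$ on $[v,v_*]$.

(b) Decompose $\zeta^2f$ into $\lesssim1$ pieces $g$, each supported in a ball $B_{r_0/4}(v_0)$ with $v_0\in\operatorname{supp}\zeta$. If $|p-v_0|\ge2r_0$, the embedding $W^{1,1}\subset L^2$ on the spheres centered at $p$ gives
$$\int gV\le C\sup_S\|V\|_{L^2(S\cap B_{10})}\int|\Pi(v-p)\nabla g|.$$
Apply Cauchy–Schwarz, and average over $p$ with the weight $f(p)/|p-v_0|$.

(c) Apply (b) to $V=|z|^{-1}1_{|z|\ge e^{-L^3}}$. This gives $\mathcal N\lesssim m(m\mathcal A/U)^{1/2}+\bar m^2$. Insert this in (a), absorb $\mathcal A$, and integrate in time. ∎

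We will also use the following consequence of (2.1). If $\|\phi\|_{C^2}\lesssim1$ and $\zeta=1$ within distance $r_0$ of $\operatorname{supp}\phi$, then
$$\Big|\frac d{dt}\int\phi f\Big|\lesssim\mathcal N+m.\tag{4.1}$$
The two terms bound the near and far parts respectively.

### 4.2. Fisher information

To a cutoff $\zeta$ we associate $\theta=\exp(-L^2(1-\zeta))$ and $I=\int\theta f|\xi|^2$. Then $|\nabla^j\theta|\lesssim\theta$. Outside $\operatorname{supp}\zeta$, the weight $\theta$ is smaller than any power of $1/N$.

**Lemma 4.2.** *Assume $\nu\lesssim1$. There is $C$, independent of $r_0$, such that for $r_0\le L^{-C}$,*
$$I'+\sum_j\int\theta f|\nabla\xi_j|^2_{\bar a^>}\le(L/r_0)^C(I+1)+L^C\min(E_1,E_2),$$
*where*
$$E_1=\iint\theta ff_*\frac{|\xi|^2}{|z|^2},\qquad E_2=\iint\theta ff_*\Big(r_0|\xi|^4+\frac{|\xi|^2}{|z|}\Big).$$
*Both integrals are over the pairs with $|z|\le r_0$ whose segment meets $\operatorname{supp}\nabla\zeta$.*

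*Proof. Step 1: An identity.* For a field $q$ of quadratic forms and a density $\mathbf F=e^W$, put $I_q(\mathbf F)=\int\mathbf F\,q(\nabla W)$. If $B$ is a divergence-free vector field, then $\langle I_q',B\mathbf F\rangle=-I_{\dot q}$, where $\dot q$ is the Lie derivative of $q$ along $B$. Differentiating this identity in the direction $B\mathbf F$ gives
$$\langle I_q',B^2\mathbf F\rangle+2\int\mathbf F\,q(\nabla BW)=I_{\ddot q}=-\int\mathbf F\big[BW\,\dot q(\nabla W)+2\dot q(\nabla W,\nabla BW)\big].\tag{4.2}$$

*Step 2: The far part.* It equals $\int f_*\sum_kB_k^2f\,dv_*-\nabla\cdot(\bar b^>f)$, where $B_k=\chi_2|z|^{-3/2}(e_k\times z)\cdot\nabla_v$. The first equality in (4.2), with $q=\theta\,\mathrm{Id}$, produces the stated dissipation. The remaining terms, including the drift, are at most $(L/r_0)^C(I+1)$.

*Step 3: The near part.* As in [GS], put $\mathbf F=ff_*$ and use the coordinates $c=(v+v_*)/\sqrt2$ and $r\sigma=z/\sqrt2$. The near contribution to $I'$ is
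$$\tfrac12\langle I_q'(\mathbf F),\kappa(r)\Delta_\sigma\mathbf F\rangle,\qquad q=\operatorname{diag}(\theta,\theta_*),\qquad\kappa=\sqrt2\,\chi_1^2r^{-3}.$$
Write $q=\Theta\,\mathrm{Id}+q'$ with $\Theta=\theta(\frac{v+v_*}2)$. The weight $\Theta$ is constant on each sphere, so the first piece contributes
$$-\int\Theta\mathbf F\Big[\kappa\big(|\nabla_\sigma\nabla_cW|^2+|\nabla_\sigma\partial_rW|^2+r^{-2}\Gamma_2(W)\big)+\kappa'\,\nabla_\sigma\partial_rW\cdot\nabla_\sigma W\Big].$$
The function $W$ is even in $\sigma$. Apart from the derivative of $\chi_1$, we have $\kappa'=-3\kappa/r$. Use $3XY\le\frac34X^2+3Y^2$ and (R2). The expression is then at most $-c\mathfrak D+(L/r_0)^C(I+1)$, where
$$\mathfrak D=\sum_k\int\Theta\mathbf F\big(|\nabla B_kW|^2+r^{-2}|B_kW|^2\big),\qquad B_k=\sqrt\kappa\,(e_k\times\sigma)\cdot\nabla_\sigma.$$

For the second piece, use $\kappa\Delta_\sigma=\sum B_k^2$ and (4.2). Only the pairs named in the statement contribute, and for them
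$$|q'|\le L^Cr\Theta,\qquad|\dot q'|\le L^Cr^{-1/2}\Theta,\qquad|\ddot q'|\le L^Cr^{-2}\Theta.$$
The term $q'(\nabla B_kW)$ is absorbed by $\mathfrak D$ because $r_0$ is small. The middle expression in (4.2) is at most $L^CE_1$. By Young's inequality, the last expression is at most $\frac c2\mathfrak D+L^CE_2$. ∎

### 4.3. A local regularity criterion

**Proposition 4.3.** *Suppose that on an interval $J$ of length $\gtrsim1$ we have $\nu\lesssim1$ and, for some $r_*\gtrsim1$,*
$$\int_{|z|\ge r_*}\frac{f_*}{|z|}\,dv_*\gtrsim1\qquad\text{for all }v\in B_1.\tag{4.3}$$
*Then on the last half of $J$,*
$$\int_{B_{1/2}}f|\xi|^2\lesssim1,\qquad\sup_{B_{1/4}}f\lesssim m_1^{1/2},\qquad\text{where }m_1=\sup_J\int_{B_1}f+e^{-L^2}.$$

Hypothesis (4.3) gives diffusion in two directions only. The third must come from the local mass, which may be very small.

*Proof. Step 1: Choice of a radius.* Fix $t_1$ in the last three quarters of $J$. Let $J'=[t_1-\delta,t_1]$, where $\delta\gtrsim1$ is small, and let $m(r)=\sup_{J'}\int_{B_r}f$.

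If $m(2/3)\le e^{-L^2}$, the Fisher information bound at $t_1$ follows from interpolation and (2.2). Otherwise, with $h=L^{-3}$, the pigeonhole principle gives $r\in[\frac23,\frac34]$ with $m(r+10h)\le2m(r)$. Write $m=m(r)$.

Take $\zeta=1$ on $B_{r+h}$, supported in $B_{r+2h}$. Take $\tilde\zeta=1$ on $B_{r+4h}$, supported in $B_{r+5h}$. We always choose $2r_0\le\min(h,r_*)$, so that $U\gtrsim1$. By (4.1) and Lemma 4.1(c), if $\delta$ is small then $\int_{B_{r+h}}f\ge m/2$ throughout $J'$.

*Step 2: Ellipticity.* We claim that there is $\varrho\gtrsim1$ such that, on the last half of $J'$,
$$\int_{B_1\cap\{d\ge\varrho\}}f\gtrsim m\qquad\text{whenever $d$ is the distance to a line.}\tag{4.4}$$
This implies $\bar a^>\gtrsim m\,\mathrm{Id}$ on $B_1$ when $r_0\le\varrho$. We need only consider lines that meet $B_2$.

Let $y=\int\zeta^4d^2f$. Since $a:\nabla^2d^2\ge2/|z|$, hypothesis (4.3) gives
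$$y'\ge L^{-C}m-L^C\sqrt{my}-L^C\tilde{\mathcal N},$$
where $\tilde{\mathcal N}$ is associated to $\tilde\zeta$ and $\int_{J'}\tilde{\mathcal N}\lesssim m^2$. Hence $y\ge L^{-C}m-L^Cm^2$ on the last half of $J'$. This proves (4.4) unless $m\gtrsim1$.

Now let $m\gtrsim1$, and fix $t$. By Lemma 4.1(c), there is $\delta'\gtrsim1$ such that $H(t)\le H(t')+m$ for $t'\in[t-\delta',t]$. For nine tenths of these $t'$ we have $\mathcal A(t')\lesssim1$. A sphere meets $\{d\le\varrho'\}\cap B_{10}$ in area at most $C\varrho'$. So Lemma 4.1(b) proves (4.4) at these times, with some radius $\varrho'\gtrsim1$.

Apply Lemma 4.1(c) again, now with $r_0\le\varrho'$. At one of these times $t'$ we obtain $\int\zeta^4f|\xi|^2\lesssim1$, and hence $\|g\|_{L^3}\lesssim1$ for $g=\zeta^4f$. By Jensen's inequality, $H(t')\le Cm\log L$. Since $m\gtrsim1$, it follows that $\int g|\log g|\le Cm\log L$ at time $t$. Thus the set $\{g>L^{C'}\}$ carries at most $m/10$ of the mass of $g$, if $C'$ is large. This proves (4.4) at time $t$.

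*Step 3: The Fisher information.* Let $\mathcal J=\int\tilde\zeta^4\theta f|\xi|^4$. Integrating one factor $f\xi=\nabla f$ by parts gives $\mathcal J\lesssim\int_{B_1}\theta f|\nabla\xi|^2+m$. So the dissipation in Lemma 4.2 is at least $L^{-C}m\mathcal J-L^C$, with $C$ independent of $r_0\le\varrho$.

The quartic part of $E_2$ is at most $2r_0m\mathcal J$. It is absorbed once $r_0\gtrsim1$ is small. On the relevant set, Cauchy–Schwarz and Hardy's inequality give
$$\theta\Big(\int_{|z|\le r_0}\frac{f_*}{|z|}\Big)^2\lesssim m(I+1).$$
So the other part of $E_2$ is $\lesssim m\mathcal J^{1/2}(I+1)^{1/2}$. Since $I\le(2m\mathcal J)^{1/2}+1$, we arrive at
$$I'\le-L^{-C}I^2+L^C.$$
Hence $I(t_1)\lesssim1$.

*Step 4: The pointwise bound.* Now take $\zeta=1$ on $B_{1/4}$, supported in $B_{1/3}$. Let $q=\lceil L^2\rceil$, $\Psi=(\theta f)^{q/2}$ and $y=\int\Psi^2$. Let $\ell=K^6m_1^{1/2}$, where $K$ is a large power of $L$. By Step 3 and Hardy's inequality, $|\bar a|\lesssim1$ on $B_{1/3}$. Therefore
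$$y'+\int|\nabla\Psi|_{\bar a}^2\lesssim\int_{B_{1/3}}(1+f)\Psi^2+\ell^q.\tag{4.5}$$

Cover $B_{1/3}$ by $\lesssim1$ balls $B$ of radius $\min(r_*,1)/100$. Let $S$ be a sphere whose center $p$ is at distance at least $r_*$ from the center of $B$. The trace inequalities and Step 3 give
$$\|f\|_{L^2(S\cap B)}\lesssim1,\qquad\|f\|_{L^1(S\cap B)}\lesssim m_1^{1/2}.$$
So $S\cap B\cap\{f>\ell\}$ has area $\lesssim K^{-6}$, and the $L^{3/2}$ norm of $1+f$ on this set is $\lesssim K^{-1}$. Use $H^1\subset L^6$ on $S$, integrate in the radius, and average over $p$ using (4.3). We obtain
$$\int_{B_{1/3}}(1+f)\Psi^2\lesssim(1+\ell)\ell^q+K^{-1}\Big(\int|\nabla\Psi|^2_{\bar a}+y\Big),$$
with a constant independent of $K$. The left side is at least $y-\ell^q$. Together with (4.5), this gives $y'\le-K^{1/2}y+K^C\ell^q$.

Initially $y\le N^{Cq}$, so $y^{1/q}\lesssim\ell$ on the last half of $J$. Since $|\nabla(\theta f)|\le N^C$ and $\ell\ge e^{-L^2}$, this implies $\|\theta f\|_\infty\lesssim\ell$. ∎

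## 5. Cores

### 5.1. Slow motion of the mass

Fix a smooth radial function $\psi$, positive away from $0$, with $\psi=|v|^2$ on $B_1$ and $\psi=1/|v|$ outside $B_2$. Call $\phi$ *admissible* if $|\nabla^j\phi|\le C\langle v\rangle^{-1-j}$ for $j\le2$.

We decompose an admissible function dyadically as $\phi=\sum_d\phi_d$. Here $\phi_1$ is supported in $B_2$ and equals $\phi$ on $B_1$, while $\phi_d$ is supported in $\{d/2\le|v|\le2d\}$ for $d\ge2$. By the decay of $f$, only $O(L)$ values of $d$ matter. Let $\eta_0>0$ be a small absolute constant.

**Lemma 5.1.** *Suppose that at time $t_1$ we have $\int_{B_1}f\in[\frac14,4]$ and $Y:=\int\psi f\le\eta_0$. If $\phi$ is admissible and agrees with an invariant on $B_1$, then*
$$\Big|\int\phi\,(f(t)-f(t_1))\Big|\le Y/L\qquad\text{for }|t-t_1|\le L^{-C}.$$

*Proof.* By a continuity argument we may assume $\int\psi f\le2Y$ and $\int_{B_1}f\in[\frac18,8]$. Note that $Y\ge N^{-C}$.

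Apply Lemma 4.1 to $f(t,dv)$, with $r_0=1/100$ and a cutoff equal to $1$ on $\{\frac13\le|v|\le3\}$ and supported in $\{\frac14\le|v|\le4\}$. Here $m\le CYd^{-2}$, while the mass near the origin gives $U\ge cd^{-3}\ge cm^2$. By (4.1), the variation of $\int\phi_df$ is $\lesssim Y|t-t_1|^{1/2}$ for $d\ge2$.

The same bound holds for $d=1$, because $\mathcal K\phi_1=0$ on $B_1\times B_1$. The other near pairs are controlled by $\mathcal N$, and the other far pairs by $CY$. Now sum over $d$. ∎

**Lemma 5.2.** *If $\nu(t_1)=1$ and $\phi$ is admissible, then $|\int\phi\,(f(t)-f(t_1))|\le1/L$ for $|t-t_1|\le L^{-C}$.*

*Proof.* By a continuity argument we may assume $\nu\le2$. The rescaling $d^2f(t_1+d^2t,dv)$ preserves this bound and shortens the time interval. So it suffices to bound the variation by $C\eta$, where $\eta=L^{-3}$, when $\phi$ is supported in $B_2$.

Let $m(t)=\int_{B_4}f$. Suppose first that
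$$\int_{|v-u|\ge\eta}\frac f{|v-u|}\ge\eta^2m(t)\qquad\text{for all $t$ and all }u\in B_4.$$
Then (4.1) and Lemma 4.1(c) give the claim.

Otherwise $\int\psi(v-u)f\le C\eta^2m$ for some $u$, at some time. Translate by $u$, normalize the mass, and apply Lemma 5.1. On the whole interval, $\int\psi(v-u)f\le C\eta^2$ and the mass near $u$ varies by at most $C\eta^2$. The claim follows again. ∎

**Definition 5.3.** A *core* at time $t_0$ is a pair $(u,R)$, with $|u|+R+R^{-1}\le N^C$, such that $\tilde f(t,v)=t_0f(t_0t,u+Rv)$ satisfies, at $t=1$,
$$\int_{B_1}\tilde f\in[\tfrac14,4],\qquad X^{-2}:=\int\psi\tilde f\le\eta_0,\qquad\int\tilde f\,\nabla\psi=0.$$
The solution in *core variables* is $X^{-3}\tilde f(1+X^{-3}t,\,v/X)$.

**Proposition 5.4.** *There is $\delta\gtrsim1$ such that for all $t_0\in[N^{-C},N]$ and all $v_0$, one of the following holds.*

1. *$f(t,v_0)\lesssim1/t_0$ for $|t-t_0|\le\delta t_0$.*
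2. *There is a core $(u,R)$ at time $t_0$ with $|v_0-u|\le2R$.*

*Proof.* We may assume $|v_0|\le N^C$. Choose $R$ so that $t_0f(t_0t,v_0+Rv)$ has $\nu(1)=1$, and work with this rescaling.

If $\int\psi(v-u)f(1)\ge\eta_0$ for all $u\in B_1$, then Lemma 5.2 gives (4.3) near $t=1$. Proposition 4.3 yields the first alternative.

Otherwise the inequality fails at some $u\in B_1$. Since $\nu(1)=1$, the mass close to $u$ lies in $[\frac12,2]$. The minimum of $u'\mapsto\int\psi(v-u')f(1)$ over $|u'-u|\le\frac1{10}$ is then attained in the interior, and it defines a core. ∎

### 5.2. The structure of a core

**Proposition 5.5.** *There is $\delta\gtrsim1$ such that, in core variables and for $|t|\le\delta X^3$,*
$$f\lesssim\langle v\rangle^{-4}\ \text{ on }B_{100X},\qquad\int_{B_{100X}}\langle v\rangle^2f\le C,\qquad\int_{|v|\ge X}\frac f{|v|}\le CX^{-3}.\tag{5.1}$$
*Suppose moreover that $X\ge L^{C_*}$, with $C_*$ large. Then there are centered Maxwellians $M(t)$, with mass in $[\frac18,8]$ and temperature in $[L^{-C},C]$, such that on $B_{100X}$,*
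$$|f-M|\le X^{-c}\langle v\rangle^{-7/2},\qquad\int_{B_{100X}}\langle v\rangle^{3/2}|f-M|\le X^{-c},\qquad|\partial_tM|\le X^{-c}\langle v\rangle^2M.\tag{5.2}$$
*The constants do not depend on $C_*$.*

*Proof. Step 1: The Fisher information.* Work first with $\tilde f$. By Lemma 5.1, near $t=1$ the quantity $\int\psi\tilde f$ is comparable to $X^{-2}$, and $|\int_{B_1}v\tilde f|\le CX^{-2}$. This gives the two integral bounds in (5.1). By Proposition 4.3, both $\tilde f$ and its Fisher information are $\lesssim1$ on $\{\frac14\le|v|\le3\}$.

Take $\zeta=1$ on $B_1$, supported in $B_2$, and $r_0=1/10$. The first inequality in Lemma 4.1(a) gives $\int(\mathcal A+\mathcal D)\,dt\lesssim1$. Lemma 4.2, with a smaller $r_0$ and the error $E_1$, gives $I'\lesssim I+1$. To prove $I\lesssim X^2$ at all times, it therefore suffices to prove it at times when $\mathcal A+\mathcal D\lesssim1$.

At such a time let $g=\zeta_1^2\tilde f$, where $\zeta_1=1$ on $B_{1/2}$ and $\zeta_1$ is supported in $B_1$. Then $D_0(g)\le C(\mathcal A+\mathcal D+1)\lesssim1$. Diagonalize the covariance $\Sigma$ of $g$, and put $E=\operatorname{tr}\Sigma$. By (3.2),
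$$(E-\Sigma_{ii})\mathcal I_{ii}\lesssim1,\qquad\text{while}\qquad\Sigma_{ii}\mathcal I_{ii}\ge c.$$
Hence every $\Sigma_{ii}\gtrsim E$, and $\operatorname{tr}\mathcal I\lesssim1/E$.

It remains to show $E\gtrsim X^{-2}$. The mean $\bar u$ of $g$ satisfies $|\bar u|\le CX^{-2}$. For $|v_*|\ge\frac12$, cut off the vector field $\Pi(z)(v-\bar u)$ to $B_{1/4}$. Near the origin its divergence is $2+O(|v-\bar u|)$. Integrating by parts against $\tilde f$ gives
$$1\le CE\int_{B_{1/4}}\tilde f\,|\Pi(z)\xi|^2.$$
Integrating in $v_*$ gives $\int_{|v|\ge1/2}\tilde f/|v|\le CE\mathcal A\lesssim E$. Therefore $X^{-2}\le L^CE+CX^{-4}$, as required.

*Step 2: The pointwise bound.* Pass to core variables. The Fisher information on $B_X$ is now $\lesssim1$, so balls of radius $L^{-C}$ carry little mass. Proposition 4.3 gives $f\lesssim1$ on $B_C$.

For $C\le d=|v_0|\le100X$, apply the same proposition to $d^3f(t_1+d^3t,\,v_0+dv/2)$. The mass near the old origin provides (4.3), and $m_1\le Cd^{-2}$. Hence $f\lesssim d^{-4}$, and (5.1) is proven.

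*Step 3: Relaxation.* By (5.1), $\bar a_{rr}\lesssim r^{-2}$ and $\operatorname{tr}\bar a\ge c/r$ for $C\le r=|v|\le X$. By (3.1), there is $K\lesssim1$ such that
$$Q(f,r^{-j})\le-cr^{-j-3}\qquad\text{for }K\le r\le X,\quad1\le j\le L^2.$$
On $\{K\le r\le\sqrt X\}$, starting from any time $t_1$, the maximum principle gives
$$f\lesssim(K/r)^{L^2}+r^{-1}\big(X^{-3/2}+e^{-c(t-t_1)X^{-3/2}}\big).$$
After a time $X^2$, it follows that
$$\sup_{2K\le|v|\le8K}f+\int_{|v|\ge2K}\frac f{|v|}\lesssim X^{-1}.$$
By (R4), $\|f\|_{C^2(B_{8K})}\lesssim1$. After a further time $X^2$, Lemma 3.3 provides Maxwellians $M(t)$ with $\|f1_{B_{8K}}-M\|_{L^1\cap L^\infty}\lesssim X^{-c}$.

Interpolating these bounds with (5.1) gives (5.2), after decreasing $c$. Since $|\int_{B_X}vf|\le C/X$, the mean of $M$ is $O(X^{-c})$, and we may replace it by zero. ∎

## 6. The linearized flow

We now prove Theorem 1.2. In this section time runs backward, and a prime denotes the derivative in backward time. Let $\phi'=\mathcal L_f^*\phi$, with datum $\phi_0$. By duality it suffices to show
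$$\|\phi\|_\infty\le\exp(L^C)\|\phi_0\|_{C^4}.$$
Put $\mathcal E_0=\int f|\nabla\phi|^2$. Let $\mathcal Z$ be the sum of $\|\phi_0\|^2_{C^4}$ and the running supremum of $\mathcal E_0$.

### 6.1. Preliminaries

**Lemma 6.1.** $|\phi|+\langle v\rangle^{-C}\sum_{j\le3}|\nabla^j\phi|\le N^C\mathcal Z^{1/2}$.

*Proof.* We have $\phi'=\bar a:\nabla^2\phi+2\bar b\cdot\nabla\phi+\mathcal R\phi$, where
$$\mathcal R\phi=\int f_*\mathcal G_v\phi(v_*)\,dv_*=\int\phi_*\,a:\nabla^2f_*\,dv_*+8\pi f\phi.$$
By (R4), the weighted derivatives are at most $N^CA$, where $A=\|\phi_0\|_{C^4}+\sup|\phi|$. Integrating by parts only once and splitting at $|z|=\eta$ gives
$$|\mathcal R\phi|\le C\int\Big(\frac{|\nabla f_*|}{|z|}+\frac{f_*}{|z|^2}\Big)|\nabla\phi_*|\le N^C\big(\eta A+\eta^{-2}\mathcal E_0^{1/2}\big).$$
Apply the maximum principle, with $\eta$ a sufficiently negative power of $N$. ∎

For the rest of this section we omit errors that are $O(N^{-A}\mathcal Z)$ for every $A$.

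For a field $q(v)$ of quadratic forms,
$$\Big(\int f\,q(\nabla\phi)\Big)'=\iint ff_*\mathcal B_q[\phi],\qquad\mathcal B_q[\phi]=2q(\nabla\phi,\nabla_v\mathcal K\phi)-\mathcal G_{v_*}\big(q(\nabla\phi)\big).\tag{6.1}$$
The integrand is $O(|z|^{-2})$ near the diagonal. By Lemma 6.1, we may and do restrict the double integrals to $|z|\ge e^{-L^2}$.

Define
$$e[\phi](v,v_*)=|z|^{-1}|\nabla^2\phi(v)\Pi(z)|^2+|z|^{-3}|\nabla\phi(v)|^2,\qquad e_*(v,v_*)=e(v_*,v).$$
Write $\mathcal B_q=\mathcal B_q^0+\mathcal B_q^1$, where $\mathcal B_q^1=2q(\nabla\phi,\nabla_v[\mathcal G_v\phi(v_*)])$ and
$$\begin{aligned}\mathcal B_q^0={}&-2a_{jk}\,q(\partial_j\nabla\phi,\partial_k\nabla\phi)+2q\big(\nabla\phi,\ \nabla a:\nabla^2\phi+2\nabla b\,\nabla\phi\big)\\&-4a_{jk}(\partial_jq)(\nabla\phi,\partial_k\nabla\phi)-(\mathcal G_{v_*}q)(\nabla\phi).\end{aligned}$$
For symmetric matrices $S$ we have $|\nabla a:S|\le C|z|^{-2}|S\Pi|$. Hence
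$$|\mathcal B_q^0|\le C\big(|q|+|z||\nabla q|+|z|^2|\nabla^2q|\big)e,\qquad|\mathcal B_q^1|\le C|q||z|^{-3/2}|\nabla\phi|\,e_*^{1/2}.\tag{6.2}$$

**Lemma 6.2.** *Let $p=9/2$ and $q_0(\eta)=|v|^{-p}(|\eta|^2+9|\Pi(v)\eta|^2)$. There is $c_0>0$ such that $\mathcal B^0_{q_0}\le-c|v|^{-p}e$ whenever $|v_*|\le c_0|v|$.*

*Proof.* In polar coordinates $\mathcal G_0=r^{-3}\Delta_\sigma-2r^{-2}\partial_r$. For $v_*=0$, Bochner's formula gives
$$r^{p+3}\mathcal B^0_{q_0}=(8-2p)\phi_r^2-\frac6r\phi_r\Delta_\sigma\phi-2|\nabla_\sigma\phi_r|^2-\frac{20}{r^2}\big(|\nabla_\sigma^2\phi|^2+(p+3)|\nabla_\sigma\phi|^2\big).$$
Here $8-2p=-1$, $|\nabla_\sigma^2\phi|^2\ge\frac12(\Delta_\sigma\phi)^2$ and $6^2<4\cdot10$. So the right side is at most $-cr^3e$. For $v_*\ne0$, apply this to $q_0(\cdot-v_*)$ and bound the difference by (6.2). ∎

### 6.2. Estimates near one core

Consider a core with $X\ge L^{C_*}$, in core variables. The constants in this subsection do not depend on $C_*$.

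Let $P$ be the $L^2(M)$ projection of $\phi$ onto the invariants, and let $|P|$ be the size of its non-constant coefficients. Then $\varphi=\phi-P$ satisfies $\varphi'=\mathcal L_f^*\varphi-P'$.

Let $r_1\gtrsim1$ be such that $r_1^2$ is a lower bound for the temperature of $M$, and put $r=|v|+r_1$. Modify $q_0$ in $B_{r_1}$ so that it is comparable to $r^{-p}\,\mathrm{Id}$ and $|\nabla^jq_0|\le Cr^{-p-j}$. Let $q=\zeta^2(v/X)q_0$, where $\zeta=1$ on $B_1$ and $\zeta$ is supported in $B_2$. Define
$$\mathcal E_1=\int M\varphi^2,\qquad\mathcal E_2=\int f\,q(\nabla\varphi),\qquad\mathcal D_1=\int M(|\nabla\varphi|^2+\varphi^2),$$
$$\mathcal D_{\rm in}=\iint_{|v|\le X}ff_*\,r^{-p}e[\varphi],\qquad\mathcal D_{\rm out}=X^{-p}\iint_{|v|>X,\ |v_*|\le2X}ff_*\,e[\varphi],$$
$$\mathcal D=\mathcal D_1+\mathcal D_{\rm in}+\mathcal D_{\rm out},\qquad\mathcal P=\mathcal E_2+\int_{B_{2X}}f|\nabla\phi|^2.$$
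Since $f\ge M/2$ on $B_{r_1}$, we have $|P|^2\lesssim\mathcal P$.

Also $e[P]\le C|P|^2(|z|^{-1}+\langle v\rangle^2|z|^{-3})$. Use the integral bounds in (5.1) where $4|z|\ge\max(\langle v\rangle,\langle v_*\rangle)$, and the pointwise bound elsewhere. This gives
$$\iint_{|v|>X,\ |v_*|\le2X}ff_*\,e[P]+X^{-p}\iint_{B_X\times B_X}ff_*\,r^p(e+e_*)[P]\ \lesssim\ X^{-3}\mathcal P.\tag{6.3}$$

**Lemma 6.3.** $\mathcal E_1'+L^{-C}\mathcal D_1\le X^{-c}\mathcal D$ *and* $|P'|^2\le X^{-c}\mathcal D$.

*Proof.* Let $\chi$ be $\varphi$ or an invariant, with $\int M\chi=0$. Put $\|\chi\|^2=\int M(|\nabla\chi|^2+\chi^2)$. We claim that
$$\Big|\int M\chi\,\mathcal L^*_{f-M}\varphi\Big|\le X^{-c}\|\chi\|\,\mathcal D^{1/2}.\tag{6.4}$$
The first assertion then follows from (R3) and (5.2). The second follows by differentiating the relations $\int M\varphi\chi=0$.

By Lemma 6.1, the Gaussian tails $|v|\ge L^2$ can be ignored. For $|v|\le L^2$, both $\bar a[f-M]$ and $\bar b[f-M]$ are $\lesssim X^{-c}$. After one integration by parts, this handles the local part of $\mathcal L^*_{f-M}$. The nonlocal part is
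$$\int(f-M)\,\Upsilon,\qquad\Upsilon=\bar a[M\chi]:\nabla^2\varphi+2\bar b[M\chi]\cdot\nabla\varphi.$$
Because $M\chi$ has mean zero,
$$|\Upsilon|\lesssim\|\chi\|\Big(\frac{|\nabla^2\varphi\,\Pi(v)|}{\langle v\rangle^2}+\frac{|\nabla^2\varphi|+|\nabla\varphi|}{\langle v\rangle^3}\Big)\lesssim\|\chi\|\langle v\rangle^{-3/2}\Big(\int_{B_{r_1}}f_*\,e[\varphi]\,dv_*\Big)^{1/2}.$$
By Cauchy–Schwarz and (5.1), the contribution of $f$ in $\{|v|>X\}$ is $\lesssim X^{(p-5)/2}\|\chi\|\mathcal D_{\rm out}^{1/2}$.

In $B_X$, take a smooth $\zeta_1$ that vanishes where $M\le X^{-c/2}$ and equals $1$ where $M\ge2X^{-c/2}$, with $c$ as in (5.2). Then $|f-\zeta_1M|\le f$, so $f-\zeta_1M$ contributes
$$\lesssim\|\chi\|\,\mathcal D_{\rm in}^{1/2}\Big(\int_{B_X}|f-\zeta_1M|\langle v\rangle^{p-3}\Big)^{1/2}\lesssim X^{-c'}\|\chi\|\,\mathcal D_{\rm in}^{1/2}.$$
The remainder $(1-\zeta_1)M$ and its gradient are $\lesssim X^{-c'}\sqrt M$. After one integration by parts, it contributes $\lesssim X^{-c'}\|\chi\|\mathcal D_1^{1/2}$. This proves (6.4). ∎

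**Lemma 6.4.** *For each fixed $\eta>0$ and large $N$,*
$$\mathcal E_2'+c\,\mathcal D_{\rm in}\le\eta\,\mathcal D_{\rm out}+L^C\big(\mathcal D_1+X^{-p-3}\mathcal P\big).$$

*Proof.* For all pairs, Young's inequality gives
$$\mathcal B^0_q\le-c\zeta^2r^{-p}e+C1_{B_{2X}}r^{-p}\big(|z|^{-3}+|z|^{-1}r^{-2}\big)|\nabla\varphi|^2,$$
$$|\mathcal B_q^1|\le1_{B_{2X}}\Big(\eta'\min(r_*,X)^{-p}e_*+\frac C{\eta'}\,r^{-2p}\min(r_*,X)^p|z|^{-3}|\nabla\varphi|^2\Big).$$
For small fixed $\eta'$, the terms containing $e_*$ are absorbed by $c\,\mathcal D_{\rm in}$ and $\eta\mathcal D_{\rm out}$. By (5.1), the term coming from $P'$ is at most
$$L^{-1}\int_{B_{2X}}fr^{-p-3}|\nabla\varphi|^2+L^C|P'|^2,$$
and Lemma 6.3 bounds $|P'|^2$. It remains to bound the errors containing $|\nabla\varphi|^2$.

Let $K_0=C(\vartheta\log L)^{1/2}$, where $\vartheta$ is the temperature of $M$ and $C$ is large. On $B_{K_0}$ we have $f\lesssim M$, so the errors there are $\lesssim\mathcal D_1$. On $B_{2X}\setminus B_X$ they are $\lesssim X^{-p-3}\mathcal P$, by (5.1).

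For $K_0\le|v|\le X$, Lemma 6.2 removes the error in $\mathcal B_q^0$ when $|v_*|\le c_0|v|$. In this region $\int f_*e\,dv_*\ge cr^{-3}|\nabla\varphi|^2$. So it suffices to show that
$$r^3\int_{|v_*|\ge c_0|v|}f_*\big(|z|^{-3}+|z|^{-1}r^{-2}\big)+r^{3-p}\int f_*\min(r_*,X)^p|z|^{-3}\longrightarrow0$$
uniformly as $N\to\infty$. We split $f_*$ into three parts.

- The Maxwellian contributes at most $C(\sqrt\vartheta/r)^p+CL^2e^{-cr^2/\vartheta}$, which tends to zero by the choice of $K_0$.
- The difference $f-M$ on $B_{100X}$ contributes $\lesssim X^{-c}$, by (5.2).
- The region $|v_*|\ge100X$ contributes $\lesssim X^{p-5}$, by (5.1). ∎

### 6.3. Proof of Theorem 1.2

Fix $t_0\in[N^{-C},N]$ and work on $[t_0,(1+\delta)t_0]$. Fix $C_*$ large enough that $X\ge L^{C_*}$ makes $X^{-c}$ dominate all the powers of $L$ arising in Section 6.2.

By Vitali's covering lemma, choose finitely many cores $(u_i,R_i)$ with $X_i\ge L^{C_*}$ so that the balls $B_{10R_i}(u_i)$ are disjoint and the balls $B_{50R_i}(u_i)$ cover $B_{2R}(u)$ for every such core $(u,R)$. By Proposition 5.4 and (5.1),
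$$f\lesssim1/t_0\qquad\text{outside }\bigcup_iB_{R_i/2}(u_i).$$

Call a pair $(v,v_*)$ *internal* if both points lie in the same ball $B_{R_i}(u_i)$, and *external* otherwise. These balls are disjoint and have mass at most $CR_i^3/t_0$. Hence, for every $v$,
$$\int_{\{v_*:\ (v,v_*)\text{ external}\}}f_*|z|^{-3}\,dv_*\lesssim1/t_0.$$
The external pairs therefore contribute to $\mathcal E_0'$ at most
$$-c\iint_{\rm ext}ff_*\,e[\phi]+L^Ct_0^{-1}\mathcal E_0.\tag{6.5}$$

For the internal pairs of one core, pass to core variables and write $\phi=\varphi+P$. Since $|\nabla P|^2$ is again an invariant, $\mathcal B_{\rm Id}[P]$ is antisymmetric in $(v,v_*)$ and contributes nothing. The other terms are bounded by (6.2), its polarized form, and (6.3). They contribute at most
$$CX^p\mathcal D_{\rm in}+L^CX^{-3}\mathcal P.\tag{6.6}$$

Now define
$$\mathcal E=\mathcal E_0+C'\sum_iX_i^p\big(\mathcal E_2^{(i)}+L^{C'}\mathcal E_1^{(i)}\big),$$
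where each core energy is converted to the original variables by the same factor as $\int f|\nabla\phi|^2$. Take $C'$ large, and then $\eta$ small. Lemmas 6.3 and 6.4 absorb the first term of (6.6) and all terms containing $\mathcal D_1$.

The pairs in $\mathcal D_{\rm out}^{(i)}$ are external, and are disjoint for different $i$. By (6.3), these terms are absorbed by (6.5), up to $L^CX_i^{-3}\mathcal P^{(i)}$. A rate $X_i^{-3}$ in core variables is a rate $1/t_0$ in the original variables, and $\sum_i\mathcal P^{(i)}\le\mathcal E$. Restoring the omitted errors, we get
$$\mathcal E'\le L^Ct_0^{-1}(\mathcal E+\mathcal Z).$$

By Lemma 6.1, $\mathcal E_0\le\mathcal E\le N^C\mathcal Z$. So $\mathcal Z$ grows by at most $\exp(L^C)$ on each interval, and $\lesssim1$ intervals cover $[N^{-C},N]$. On $[0,N^{-C}]$, use (6.5) with no cores and the bound $f\le N^C$. Lemma 6.1 now completes the proof. ∎

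## 7. The bootstrap argument and Gevrey regularity

We return to (1.2). Put $\rho(t,y)=\int G\,dw$ and $\alpha=1/(2s)$. For small data, $G(1)\le e^{-\langle w\rangle^\alpha}$. From now on constants may depend on $s$.

### 7.1. Commuting vector fields

For a non-increasing function $r(t)\in[1/t,1]$, let
$$Z=(r\nabla_y,\ \nabla_w-t^{-1}\nabla_y).$$
The fields $\nabla_y$ and $\nabla_w-t^{-1}\nabla_y$ commute with $\mathcal T$ and with convolution in $w$. Define
$$Y_k(t,y)=\sup_w\langle w\rangle^4|Z^kG|,\qquad\beta=Y_0+Y_1+Y_2+\sup_w\langle w\rangle^4\frac{|ZG|^2}G,$$
$$\mathcal R_k=\sum_{j=3}^{k-1}\binom kjY_jY_{k+2-j}+\sum_{j=1}^{k-1}\binom kjY_jY_{k-j}.$$

**Lemma 7.1.** *For $k\ge1$,*
$$(\mathcal T-\bar a[G]:\nabla_w^2)\big(\langle w\rangle^8|Z^kG|^2\big)\le Ck^2\beta\langle w\rangle^{-1}Y_k^2+CY_k\mathcal R_k.$$

*Proof.* Apply $Z^k$ to (1.2), use the Leibniz rule, and note that $|\bar a[Z^jG]|\le CY_j/\langle w\rangle$. The derivative of $r$ has a good sign. The only terms of order $k+1$ are the $k$ terms $\bar a[ZG]:\nabla_w^2Z^{k-1}G$. For symmetric $S$, Cauchy–Schwarz gives an inequality of Oleinik type,
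$$|\bar a[ZG]:S|^2\le C\beta\langle w\rangle^{-1}\operatorname{tr}(S\,\bar a[G]\,S).$$
So these terms, and those coming from the weight, are absorbed by the good term $-2\langle w\rangle^8|\nabla_wZ^kG|^2_{\bar a}$. ∎

The difference $d$ of two solutions $G$ and $\tilde G$ satisfies
$$(\mathcal T-\bar a[G]:\nabla_w^2)d=\bar a[d]:\nabla_w^2\tilde G+8\pi(G+\tilde G)d.\tag{7.1}$$

**Proposition 7.2.** *There is a unique local solution in the class of Theorem 1.1(1). It continues as long as $\mathcal Y=\sup_y(Y_0+Y_1+Y_2)$ is bounded, with $r=1$. As $\|F_0\|_{\mathcal G^s}\to0$, it exists on any given interval, and each norm $\sup\langle w\rangle^n|\nabla^jG|$ tends to zero there.*

*Proof.* Iterate the linear equation $\mathcal TG_{n+1}=Q(G_n,G_{n+1})$. It preserves non-negativity and can be solved by vanishing viscosity. The computation in Lemma 7.1 applies to it, and $\beta\le C\mathcal Y$ by (2.2).

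The maximum principle closes the estimates for $k\le2$ on a time interval of length $c/\mathcal Y$. For $k\ge3$ the inequality is linear in $Y_k$. Higher weights follow from the maximum principle and interpolation. Convergence and uniqueness follow from (7.1) and its analogue for the iterates, in the norm $\sup\langle w\rangle^4|d|$. ∎

### 7.2. Bootstrap assumptions

Let $\Lambda(t)=\log^{C_0}(t+2)$, where $C_0\ge2$ is fixed in Section 8.2. Assume that on $[1,T_*]$,
$$\langle w\rangle^6G\le\Lambda\,(\rho+t^{-1}),\qquad\langle w\rangle^{30}|\nabla^j_{y,w}G|\le t^{30}\quad(j\le30).\tag{B}$$

**Lemma 7.3.** $G\le\exp\big(C\Lambda\log(t+2)-\langle w\rangle^\alpha\big)$.

*Proof.* For $|w|\le C\Lambda$ this follows from (B). Elsewhere the right side is a supersolution for $\mathcal T-Q(G,\cdot)$. Where $\rho\ge1/t$, this follows from Lemma 3.2. Where $\rho<1/t$, it follows from $|\bar a[G]|+G\le C\Lambda/t$. ∎

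Near vacuum, the factor $k^2\beta$ in Lemma 7.1 is too large to propagate Gevrey regularity directly. The next lemma shows that $\beta$ is small wherever ellipticity is weak.

**Lemma 7.4.** *Let $r=1$ and $\Gamma\ge2$. If $1+\Gamma^{-1}\le t\le\min(\Gamma,T_*)$, then $\beta\le\Gamma^C\rho^c$.*

*Proof.* Fix $(t,y,w_0)$, and assume $\rho\le1$. Enlarge $\Gamma$ so that $|w_0|\le\Gamma$. Return to $F$, and move the point to $(t,x,v)=(0,0,0)$ by a Galilean transformation.

Write $\approx$ for equality up to $\Gamma^C\rho^c$ in the norm $[\,\cdot\,]_4$ in $v$. By interpolation and (2.2), at $(t,x)=(0,0)$ we have $F\approx0$ and $\nabla_xF\approx0$. Since $F\ge0$, the matrix $H(v)=\nabla_x^2F(0,0,v)$ is at least $-\Gamma^C\rho^c\langle v\rangle^{-6}$.

As $Q$ is quadratic, the equation gives $\partial_tF\approx0$ and $\partial_t^2F\approx Hv\cdot v$ at $(0,0)$. Hence
$$F(t,0,v)\approx t^2g(v)+O(\Gamma^C|t|^3),\qquad g=\tfrac12H(v)v\cdot v.$$
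Inserting this in the equation,
$$\partial_tF(t,0,0)=t^4\,\bar a[g](0):H(0)+O\big(\Gamma^C(|t|^5+\rho^c)\big).$$

Let $h=|H(0)|$. Unless $h\le\Gamma^C\rho^{c'}$ already, we have $g\ge ch|v|^2$ on a cone of fixed aperture and length $h/\Gamma^C$. Then $\bar a[g](0):H(0)\ge(h/\Gamma^C)^C$. Integrate over $[-\tau,0]$ and use $F(-\tau,0,0)\ge0$:
$$\tau^5(h/\Gamma^C)^C\le\Gamma^C(\tau^6+\rho^c).$$
Choosing $\tau$ to be a large power of $h/\Gamma^C$ gives $h\le\Gamma^C\rho^{c'}$.

Thus all derivatives of $G$ of order at most two are bounded by $(\Gamma\langle w_0\rangle)^C\rho^c$. Interpolation with (B) restores the weight. Finally apply (2.2), with $d$ a small power of $\rho$. ∎

**Proposition 7.5.** *There are $C$ and $\sigma_0$, depending only on $s$, such that $Y_k\le(2t)^{C(k+1)}(k!)^{\sigma_0}$ for all $k$.*

*Proof.* Take $r=1$, $T\le T_*$ and $k\ge3$. Let $X_k$ and $R_k$ be the suprema of $Y_k$ and $\mathcal R_k$ over $t\le T$ and all $y$. Let $\Gamma$ be a large power of $2Tk$, and let
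$$E=\{t\ge1+\Gamma^{-1},\ \ |w|\le\Gamma,\ \ \rho\ge\Gamma^{-C}\}.$$
By (B) and Lemma 7.4, outside $E$ the coefficient $Ck^2\beta/\langle w\rangle$ is bounded by a function of $t$ whose integral is at most $1/2$. The maximum principle gives
$$X_k\le C^k(k!)^s+C\Gamma^4\sup_E|Z^kG|+CTR_k.$$

Around each point of $E$, we have $\bar a[G]\ge\Gamma^{-C}$ on a backward cylinder of size $\Gamma^{-C}$. There
$$|(\mathcal T-\bar a:\nabla_w^2)Z^kG|\le\Gamma^C\big(|\nabla_wZ^kG|+X_k+R_k\big).$$
Apply the kinetic estimate in (R4) to the scalar products of $Z^kG$ with unit tensors. On cylinders smaller by a further power of $\Gamma$, the gradient term is absorbed in the usual way. We obtain a local bound $\|Z^kG\|_{C^{\gamma_0}}\le\Gamma^C(X_k+R_k)$. Interpolating with $X_{k-1}$ gives $\sup_E|Z^kG|\le\Gamma^{-5}X_k+\Gamma^C(X_{k-1}+R_k)$. Therefore
$$X_k\le C^k(k!)^s+(2Tk)^C(X_{k-1}+R_k).$$

For $3\le j\le k-1$ we have
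$$\binom kj\Big(\frac{j!\,(k+2-j)!}{k!}\Big)^{\sigma}\le(k+2)^2(6/k)^{\sigma-1}.\tag{7.2}$$
By induction, $X_k\le B^{2k-5}(k!)^{\sigma_0}$ for $k\ge3$, provided $\sigma_0$ is large and $B$ is a large power of $2T$. ∎

## 8. The evolution of a leaf

Fix a leaf. By translation invariance we take it to be $y=0$, and all constants are uniform in this choice. Let $\delta=10^{-3}$. Constants are chosen in the order
$$\sigma,\ C_1,\ C_2,\ C_3,\ C_0,\ t_0,\ \varepsilon_0.$$
By Proposition 7.2, we may assume that any given finite set of norms of $G$ is as small as we wish on $[1,t_0]$.

Let $T>t_0$ be the first time at which $\rho(t,0)=t^{-1-3\delta}$. If there is no such time, put $T=T_*$.

### 8.1. Before relaxation

We use the interpolation inequality
$$\|\nabla^kg\|_\infty\le C^kk!\Big(h^{-k}\|g\|_\infty+h^k\frac{\|\nabla^{2k}g\|_\infty}{(2k)!}\Big),\qquad0<h\le1,\tag{8.1}$$
on convex sets comparable to a unit ball. It follows from Taylor's formula, because the coefficients of a polynomial of degree less than $2k$ are at most $C^k$ times its supremum on a fixed ball.

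**Proposition 8.1.** *Let $r=t^{-2/3}$. There are $\sigma$ and $C_1$, depending only on $s$, such that with $\lambda=\log^{C_1}t$, for $\sqrt{t_0}\le t\le T$ and $|y|\le r$,*
$$Y_k\le Ct^{-1-\delta}\lambda^k(k!)^\sigma\quad(k\ge0),\qquad G\le Ce^{-\langle w\rangle^{\alpha/2}}.$$

*Proof.* Let $d=1-|y|^2/r^2+t^{-40}$ and $\Theta=d^{1/\log t}\in[e^{-40},2]$. For $|w|\le t^{1/4}$, the lateral boundary $|y|=r$ is an outflow boundary, and $\mathcal Td\le(2d-1)/t$. Hence
$$\mathcal T\log\Theta\le\frac Ct-\frac1{t\,d\log t}.\tag{8.2}$$
We prove that
$$\Theta\langle w\rangle^4|Z^kG|<t^{-1-\delta}\lambda^k(k!)^\sigma\qquad\text{for all }k.\tag{8.3}$$

*Step 1: Large $k$ or large $w$.* Let $c_1=\min(\delta/4,\alpha/8)$. For $k\ge t^{c_1}$, (8.3) follows from Proposition 7.5 if $\sigma$ is large. For $k\le t^{c_1}$ and $|w|\ge t^{1/4}$, it follows by interpolating Proposition 7.5 with Lemma 7.3. Both bounds hold with room to spare.

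So if (8.3) fails, there is a first time $t\ge t_0$ at which equality holds, with $k\le t^{c_1}$ and $|w|<t^{1/4}$.

*Step 2: Small $k$.* Up to that time, the equation gives $|\partial_tG|\le C\lambda^2t^{-2-2\delta}$ in the shrinking ball. Interpolating $\rho(t,0)\le t^{-1-3\delta}$ with the gradient bound gives $G(t,0,w)\le C\lambda t^{-1-3\delta/2}$.

Let $t'=t^{1-\delta/10}$. For $|y|\le r(t)$, the values of $G$ at times $t$ and $t'$ differ by at most $C\lambda^2t^{-1-3\delta/2}$. Since $G(t',-y,w)\ge0$,
$$G(t',y,w)\le2G(t',0,w)+C\Big(\frac{r(t)}{r(t')}\Big)^2\lambda^2t'^{-1-\delta}.$$
The last term equals $C\lambda^2t^{-1-\delta}(t'/t)^{1/3-\delta}$. Using Lemma 7.3 to insert the weight, we conclude that
$$Y_0\le t^{-1-\delta-c_2},\qquad c_2=\delta/40.$$
Interpolate by (8.1) with the bound of order $2k$. This improves (8.3) by the factor $C_\sigma^kt^{-c_2/2}$. So equality forces $k\ge c_3\log t$, where $c_3>0$ does not depend on $C_1$.

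*Step 3: Intermediate $k$.* By (B), the bounds of order at most two extend a relative distance $t^{-40}$ beyond the ball. So (2.2) gives $\beta\le C\lambda^2t^{-1-\delta}/d$. At the point of equality, (7.2) gives $\mathcal R_k\le Ck^3\lambda^2t^{-1-\delta}Y_k$.

At that point the ratio of the two sides of (8.3) attains its maximum. Lemma 7.1 and (8.2) then give
$$0\le\frac{Ck^3\lambda^2t^{-1-\delta}}d-\frac1{t\,d\log t}+\frac Ct-\frac{kC_1}{t\log t}.$$
The second term dominates the first, since $k^3\le t^{3\delta/4}$. The fourth dominates the third if $C_1$ is large. This contradiction proves (8.3).

*Step 4: The tail.* In the shrinking ball, $Q(G,e^{-\langle w\rangle^{\alpha/2}})\le Ct^{-1-\delta}e^{-\langle w\rangle^{\alpha/2}}$. Apply the maximum principle on $\{|w|\le t^{1/4}\}$, and use Lemma 7.3 elsewhere. ∎

### 8.2. Relaxation

Suppose $T<T_*$. In this subsection $\Lambda=\Lambda(T)$. Put
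$$m=\rho(T,0)=T^{-1-3\delta},\qquad\tau=m(t-T),\qquad\eta=T^{3/4}y,\qquad g=G/m,\qquad S=\Lambda^{C_3}.$$
Then
$$\partial_\tau g+\epsilon(\tau)\,w\cdot\nabla_\eta g=Q(g,g),\qquad0<\epsilon(\tau)\le T^{-1/5}.$$
Let $h$ be the homogeneous solution with datum $G(T,0,\cdot)/m$.

**Proposition 8.2.** *Let $C_3$ be large depending on $s$, and let $C_0$ be large depending on $s$ and $C_3$. Then:*

1. *$[h(\tau)]_{200}\le\Lambda^{1/2}$ for $\tau\le S$.*
2. *There is a Maxwellian $M_1$ with $[h(S)-M_1]_{40}\le T^{-1}$.*
3. *$\langle w\rangle^{40}|\nabla^j_{\eta,w}(g-h)|\le T^{-1/20}$ for $j\le40$, $|\eta|\le\frac12$, $\tau\le S$ and $t\le T_*$.*

*Proof. Step 1: The homogeneous solution.* The datum $h(0)$ has unit mass. Apply the Landau–Kolmogorov inequality, using the derivatives of order $\lceil\log T\rceil$ from Proposition 8.1. This gives $\|h(0)\|_{C^n}\le(\log T)^{C_n}\|h(0)\|_\infty$. The case $n=1$ and the unit mass give $\|h(0)\|_\infty\le(\log T)^C$. With the tail bound, we obtain
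$$[h(0)]_n\le(\log T)^{C_n},$$
where $C_n$ does not depend on $C_0$.

Lemma 3.1, with $n\ge\max(200,4C_3)$, now gives (1) once $C_0$ is large. By Lemma 3.2, $h\le\exp(\Lambda-\langle w\rangle^{\alpha/2})$. Apply Lemma 3.3 with $\Gamma=K:=\Lambda^{3/\alpha}$ and $\epsilon=e^{-\Lambda}$. After interpolation, this gives (2).

*Step 2: The linear estimate in strong norms.* Put
$$k=\lceil\Lambda^2S\rceil,\qquad K'=(k+K)^{8/\alpha},\qquad\omega=\min\big(1,\exp(K^{\alpha/4}-\langle w\rangle^{\alpha/4})\big).$$
Both $k$ and $K'$ are bounded by powers of $\log T$. With a large fixed $C$, define
$$\|u\|_{(n)}=\sup_{\tau\le S,\ w}\ \omega^{-1}\langle w\rangle^{-C}\|u(\tau)\|_{C^{n,1/2}(B_1(w))}.$$
Suppose that $\partial_\tau u=\mathcal L_hu+\Sigma$, where $u(0)$ and $\Sigma$ are supported in $B_{2K'}$. We claim that
$$\|u\|_{(80)}\le T^{o(1)}A,\qquad A=\|u(0)\|_{(80)}+\|\Sigma\|_{(78)}.\tag{8.4}$$

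Let $U=\sup|u|/\omega$. For $|w|\ge K$, Lemma 3.2 gives $Q(h,\omega)\le-c\langle w\rangle^{-3}\omega$. In the same region, the decay of $h$ gives $|Q(u,h)|\le o(1)\,U\langle w\rangle^{-3}\omega$. By the maximum principle,
$$U\le C\sup_{B_K}|u|+T^{o(1)}A.$$
By (R4), $\|u\|_{(80)}\le K^C(U+T^{o(1)}A)$. By Theorem 1.2 with $N=S$,
$$\|u\|_{(C^4)^*}\le\exp\big(C(\log\log T)^C\big)A=T^{o(1)}A.$$
Interpolating $\sup_{B_K}|u|$ between the last two bounds proves (8.4).

*Step 3: An approximate solution.* Consider polynomials $u=\sum_{|\gamma|\le k}u_\gamma(\tau,w)\eta^\gamma$, with the norm $\sum2^{|\gamma|}\|u_\gamma\|_{(80)}$. Let $\pi$ denote truncation to degree $k$. Let $\chi$ be a smooth function equal to $1$ on $B_{K'}$ and supported in $B_{2K'}$. We solve
$$\partial_\tau u=\mathcal L_hu+\chi\,\pi\big[Q(u,u)-\epsilon\,w\cdot\nabla_\eta u\big],$$
where $u(0)$ is $\chi$ times the Taylor polynomial of $g(0)-h(0)$ at $\eta=0$.

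By Proposition 8.1, each $\eta$ derivative gains a factor $T^{-1/12}$. By interpolation with the tail bound, the $\eta$ derivatives of $g(0)$ of order $1\le j\le k+1$ have norm at most $T^{-j/13}$. By (8.4) and the contraction principle, there is a solution $u$ of norm at most $T^{-1/14}$.

For $|\eta|\le1$, the function $h+u$ satisfies the equation and the initial condition for $g$ up to errors at most $C2^{-k}\langle w\rangle^{-4}$.

*Step 4: Comparison.* Apply the maximum principle to the analogue of (7.1) for $d=g-h-u$, on the region
$$|w|\le T^{1/10},\qquad|\eta|\le1-T^{-1/10}\tau.$$
The lateral boundary is an outflow boundary, and Lemma 7.3 controls larger $w$. As long as $\langle w\rangle^4|d|\le1$, the growth rate is at most $C\Lambda$. Hence
$$\langle w\rangle^4|d|\le Ce^{C\Lambda S}2^{-k}\le e^{-\Lambda}.$$
This is smaller than any power of $1/T$. Interpolation with Proposition 7.5 and Lemma 7.3 gives (3). ∎

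### 8.3. After relaxation

Let $t_1=T+S/m$.

**Proposition 8.3.** *There are $C_2$, depending only on $s$, times $t_j$ and Maxwellians $M_j$ with the following properties. With $\kappa_j=\Lambda(t_j)^{C_2}$, we have $t_{j+1}\in[\kappa_jt_j,2\kappa_jt_j]$. For $t_j\le t\le\min(t_{j+1},T_*)$ and $i\le30$, at $y=0$,*
$$\langle w\rangle^{30}\big|(t_j^{-3/4}\nabla_y,\nabla_w)^i(g-M_j)\big|\le(mt)^{-1/2}t^{-1/500}.$$
*The difference $[M_{j+1}-M_j]_{30}$ obeys the same bound.*

*Proof.* Take $C_3\ge4C_2$, so that $mt_j\ge\kappa_j^3$. At stage $j$ we use
$$\eta=t_j^{3/4}y,\qquad M=M_j,\qquad u=g-M,\qquad\epsilon=\epsilon_j=(mt_j)^{-1}t_j^{-1/100},\qquad\mu=M+\epsilon.$$
The mean velocity, temperature and inverse temperature of $M$ will be at most $\Lambda(t_j)$. In this proof, $\lesssim$ allows powers of $\Lambda=\Lambda(t_j)$ whose exponents depend only on $s$.

Let $W=\Lambda^{3/\alpha}$. For $|w|\ge W$, the function $u$ and its derivatives are smaller than any power of $1/(t\langle w\rangle)$, by Lemma 7.3 and Proposition 7.5. We omit the resulting errors.

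We integrate over a ball in $\eta$ whose radius starts at $1$ and decreases at the speed of particles with $|w|=W$. Its radius stays above $1/2$, and the transport flux has a good sign. Set
$$E=\sum_{|\gamma|\le35}\iint\frac{|\partial_\eta^\gamma u|^2}\mu\,dw\,d\eta,\qquad\|u\|=\|u\|_{H^{35}_{\eta,w}}.$$
We prove by induction that, at time $t_j$,
$$E\le\epsilon_j,\qquad\|u\|^2\le\epsilon_jt_j^{1/200}.\tag{8.5}$$
For $j=1$ this follows from Proposition 8.2.

*Step 1: The energy estimate.* Write $\partial_\eta^\gamma u=\mu\varphi$ and $\varphi=\zeta P+\varphi^\perp$. Here $P$ is the $L^2(M)$ projection of $\varphi$ onto the invariants, and $\zeta$ equals $1$ on $B_W$ and is supported in $B_{2W}$. Let
$$\mathcal D=\sum_\gamma\iint\mu\big(|\nabla_w\varphi^\perp|^2+|\varphi^\perp|^2\big).$$
By the conservation laws,
$$\int\varphi\,\mathcal L_M(\mu\varphi)=\int\varphi^\perp\mathcal L_M(M\varphi^\perp)+\epsilon\int\varphi^\perp\mathcal L_M\varphi^\perp+\epsilon\int\varphi^\perp\mathcal L_M(\zeta P).$$

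The first term is coercive by (R3). The second is $-\epsilon\int|\nabla\varphi^\perp|^2_{\bar a[M]}$, plus terms that contain a factor of $M$ or $\nabla^2M$. After summing and integrating in $\eta$, the latter are $\lesssim\sqrt\epsilon\,\mathcal D$, and the third term is $\lesssim(\epsilon\mathcal DE)^{1/2}$. With Poincaré's inequality on $B_{2W}$, the total is at most $-\Lambda^{-C}\mathcal D+\Lambda^C\epsilon E$.

The term $Q(u,u)$ also pairs only with $\varphi^\perp$. Write it in divergence form, and use $|\nabla\log\mu|\lesssim1$ and $\|\bar a[u]\|_{L^\infty_w}+\|\bar b[u]\|_{L^6_w}\lesssim\|u\|_{L^2_w}$. Since $H^{35}_\eta$ is an algebra, its contribution is $\lesssim(\mathcal DE)^{1/2}(\mathcal D+E)^{1/2}$. Therefore
$$\frac{dE}{d\tau}+\Lambda^{-C}\mathcal D\lesssim\epsilon E+E^2+E\mathcal D.$$
The interval $[t_j,2\kappa_jt_j]$ has length at most $2\kappa_jmt_j\ll\Lambda^{-C}/\epsilon$ in the variable $\tau$. So $E\le2\epsilon$ there, and $\int\mathcal D\,d\tau\lesssim\epsilon$. Unless $T_*$ is reached first, we can choose $t_{j+1}\in[\kappa_jt_j,2\kappa_jt_j]$ with
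$$\mathcal D(t_{j+1})\lesssim\epsilon/(mt_j).\tag{8.6}$$

*Step 2: Derivatives in $w$.* The unweighted energy estimate gives
$$\frac d{d\tau}\|u\|^2+\Lambda^{-C}\|\nabla_wu\|^2\lesssim\|u\|^2+\|u\|\,\|\nabla_wu\|^2$$
while $\|u\|\le1$. By interpolation in $w$, $\|u\|\le h\|\nabla_wu\|+h^{-35}\Lambda^CE^{1/2}$ for $0<h\le1$. While $\|u\|$ is small, it follows that $\frac d{d\tau}\|u\|^2+\|u\|^2\lesssim E$. Thus
$$\|u\|^2\le e^{-m(t-t_j)}\epsilon\,t_j^{1/200}+\Lambda^C\epsilon.\tag{8.7}$$
By Sobolev embedding, this gives the stated bound on $g-M_j$.

*Step 3: Restarting.* At $t_{j+1}$ write $u=MP(\eta)+u^\perp$, with $P$ corresponding to $\gamma=0$. By (8.6), the energy $E$ of $u^\perp$ is $\lesssim\epsilon/(mt_j)$. The coefficients of $P$ are $\lesssim\sqrt\epsilon$ in $H^{35}_\eta$.

Define $M_{j+1}=Me^{P(0)}$. This is a Maxwellian, comparable to $M$ on $B_{2W}$. Its parameters differ from those of $M$ by $\lesssim\sqrt{\epsilon_j}$, and these differences have a small sum. We have
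$$g-M_{j+1}=M\big(P(\eta)-P(0)\big)+u^\perp-M\big(e^{P(0)}-1-P(0)\big).$$

Let $\vartheta=t_j/t_{j+1}$. The new ball is smaller by the factor $\vartheta^{3/4}$, and $\epsilon_{j+1}=\vartheta^{1.01}\epsilon_j$. By Sobolev embedding, restricting to the smaller ball and rescaling is bounded on $H^{35}_\eta$. It gains a factor $\vartheta^{3/4}$ on functions that vanish at $\eta=0$. The new energy is therefore
$$\lesssim\vartheta^{3/2}\epsilon_j+\vartheta^{-1.01}\frac{\epsilon_j}{mt_j}+\epsilon_j^2.$$
Since $mt_j\ge\kappa_j^3$, this is at most $\epsilon_{j+1}$ if $C_2$ is large. The second bound in (8.5) follows from (8.7). ∎

## 9. Conclusion of the proof

*Proof of Theorem 1.1.* We improve (B) by a factor $\frac12$ at an arbitrary leaf.

- For $t\le t_0$, this follows from the smallness of the data.
- For $t_0\le t\le T$, Proposition 8.1 gives $\langle w\rangle^6G\le1/t$.
- For $t\ge T$, Propositions 8.2 and 8.3 give $\rho\ge m/2$ and $\langle w\rangle^6G\le Cm\Lambda(T)^{1/2}$.

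In the last two cases the same propositions give $\langle w\rangle^{30}|\nabla^j_{y,w}G|\le t^{3j/4}$ for $j\le30$. So (B) is improved uniformly in $y$. By continuity and Proposition 7.2, the solution is global. This proves (1).

The same bounds give $\langle w\rangle^6G\le1/t_0$ for all $t\ge1$. Since $t_0$ can be taken arbitrarily large when the data are small enough, (2) follows.

For (3), set $M_\infty(y,\cdot)=0$ if the leaf $y$ has $T=\infty$. Otherwise set $M_\infty(y,\cdot)=m\lim_jM_j$. For $t\ge t_1$, Proposition 8.3 gives
$$\langle w\rangle^6|G-M_\infty|\le Cm^{1/2}t^{-1/2}.$$
For $t_0\le t\le t_1$, both $\langle w\rangle^6G$ and $\langle w\rangle^6M_\infty$ are at most $t^{-1/2}$. The convergence is uniform, so $M_\infty$ is continuous.

Finally, $v=y+w/t$ satisfies $\mathcal Tv=0$, so the maximum principle propagates polynomial decay in $v$ on bounded time intervals. Hence $\iint G$, $\iint|v|^2G$ and $\iint|w|^2G$ are conserved. No mass escapes to infinity, and $\iint M_\infty=\iint F_0$. ∎
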